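\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{conjecture}[prop]{Conjecture}
\newtheorem{question}[prop]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\Gamma}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Fol}{\text{\textup{F\o l}}}

\title{Superpolynomial Growth Implies Rough Slow Variation\\ of the Isoperimetric and Spectral Profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

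\begin{abstract}
We show that a vertex-transitive graph has polynomial growth as soon as its isoperimetric or spectral profile falls by a factor of more than $2+\eps$ between volumes $v$ and $Kv$, for a single $v$ at which the profile is small enough in terms of $K$, $\eps$ and the degree. It follows that in every vertex-transitive graph of superpolynomial growth both profiles are within a constant factor of slowly varying functions, as conjectured by Hutchcroft. We obtain an analogue for unimodular locally compact groups, and a version of Gromov's theorem whose hypothesis is doubling of the F\o lner function at one scale.
\end{abstract}

\section{Introduction}
The classical inequality of Coulhon and Saloff-Coste \cite{csc} turns a lower bound on the volume growth of a group into lower bounds on its isoperimetric and spectral profiles. Let us recall the definitions. Suppose $\G$ is a vertex-transitive graph of degree $d$ (our graphs are always connected and locally finite), and write $\beta_\G(n)$ for the size of a ball of radius $n$. For $p\in\{1,2\}$ and finitely supported $f:\G\to[0,\infty)$, set
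\[
\E_p(f)=\frac1{2d}\sum_{x\in\G}\sum_{y\sim x}|f(x)-f(y)|^p,\qquad
\Lambda_p(v)=\inf\bigl\{\E_p(f):\|f\|_p=1,\ |\{f>0\}|\le v\bigr\}.
\]
By the co-area formula, $\Lambda_1(v)$ is the least value of $|\partial A|/(d|A|)$ over non-empty sets of size at most $v$, where $\partial A$ is the edge boundary. This is the \emph{isoperimetric profile} of $\G$, and $\Lambda_2$ is its \emph{spectral profile}. If $\G$ has polynomial growth of degree $q\ge1$ then $\Lambda_p(v)\asymp v^{-p/q}$, whereas if $\G$ has superpolynomial growth then $\Lambda_p$ decays more slowly than any power of $v$.

The last fact says nothing about how the decay is shared out between scales: it allows long plateaux separated by sudden drops. Hutchcroft conjectured that such drops do not occur. A positive monotone function $\ell$ is \emph{slowly varying} if $\ell(2v)/\ell(v)\to1$ as $v\to\infty$, and \emph{roughly slowly varying} if it agrees with a slowly varying function up to multiplicative constants in its value and its argument.
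\begin{conjecture}[Hutchcroft \cite{hut}]\label{conj:hut}
The isoperimetric and spectral profiles of a vertex-transitive graph of superpolynomial growth are both roughly slowly varying.
\end{conjecture}
Hutchcroft observes that this holds wherever the profiles have been computed, and establishes regularity in some further examples, such as the first Grigorchuk group. For general graphs his paper leaves open even the bound $\Lambda_1(2v)\gg\Lambda_1(v)$.

In this paper we prove Conjecture~\ref{conj:hut}, by showing that a single drop by a factor larger than $2$ already forces polynomial growth.
\begin{theorem}\label{thm:main}
For every $K\ge1$ and $\eps\in(0,1]$ there exists $\delta=\delta(K,\eps)>0$ such that the following holds for $p\in\{1,2\}$. Suppose $\G$ is a vertex-transitive graph of degree $d$, and that
\[
\Lambda_p(v)>(2+\eps)\Lambda_p(Kv)\qquad\text{and}\qquad\Lambda_p(Kv)\le\delta/d^p
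\]
for some $v>0$. Then $\G$ has polynomial growth.
\end{theorem}
Conversely, every infinite vertex-transitive graph of polynomial growth satisfies these hypotheses for some $K$ and all large $v$. The second hypothesis cannot be omitted, since the product of the $3$-regular tree and the $4$-cube has $\Lambda_1(1)=1$ and $\Lambda_1(16)\le3/7$.
\begin{corollary}\label{cor:slow}
Let $p\in\{1,2\}$, and suppose $\G$ is a vertex-transitive graph of superpolynomial growth. Then
\[
\limsup_{v\to\infty}\frac{\Lambda_p(v)}{\Lambda_p(Kv)}\le2\qquad\text{for every }K\ge1,
\]
and for large $v$ the profile $\Lambda_p$ is within a factor $3$ of a slowly varying function. In particular, Conjecture~\ref{conj:hut} is true.
\end{corollary}

The proof takes place in the automorphism group of $\G$, and extends to other locally compact groups. Given a unimodular locally compact group $G$ with Haar measure $\mu$, and a Borel probability measure $\nu$ on $G$, define
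\begin{equation}\label{eq:energy}
\E_p(f)=\frac12\int_G\int_G|f(xs)-f(x)|^p\,d\mu(x)\,d\nu(s)
\end{equation}
for continuous compactly supported $f:G\to[0,\infty)$. Define $\Lambda_p$ as before, with $\mu$ in place of cardinality.
\begin{theorem}\label{thm:lc}
Let $K\ge1$, $\eps\in(0,1]$ and $p\in\{1,2\}$. Let $G$ be a unimodular locally compact group generated by a precompact symmetric open set $S$ containing the identity, and let $\nu$ be a probability measure dominating a positive multiple of $\mu|_S$. If $G$ does not have polynomial growth then $\Lambda_p(v)\le(2+\eps)\Lambda_p(Kv)$ for all sufficiently large $v$.
\end{theorem}

Our value of $\delta$ in Theorem~\ref{thm:main} is ineffective, because we appeal to the structure theorems for approximate groups of Breuillard, Green and Tao \cite{bgt} and Carolino \cite{car}. (Gupta \cite{gupta} has recently given a quantitative form of the first of these, which we do not use.) Without any structure theory, the argument yields the following effective statement. Its conclusion fails for large $n$ if $\G$ has exponential growth, so it suffices for the isoperimetric half of Conjecture~\ref{conj:hut} in that case.
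\begin{theorem}\label{thm:effective}
For every $K\ge1$ and $\eps\in(0,1]$ there is an integer $k\ll_\eps K^{O(1)}$ such that the following holds. Suppose $\G$ is a vertex-transitive graph of degree $d$ with $\Lambda_1(v)>(2+\eps)\Lambda_1(Kv)$, and that $n\ge2k$ is an integer with $kdn\Lambda_1(Kv)<1$. Then $\beta_\G(mn)\le k^{5^km}v$ for all $m\in\N$.
\end{theorem}

Here are two consequences of these results.
\begin{itemize}
\item Breuillard, Green and Tao \cite[Corollary 11.2]{bgt} show that doubling of the volume at one large scale implies polynomial growth, and Tessera and Tointon \cite{ttTrof,ttDoub} extend this to vertex-transitive graphs. The same is true of the \emph{F\o lner function} $\Fol(n)$, the least size of a non-empty finite set $A$ with $|\partial A|\le|A|/n$. Precisely, for each $K$ there is $n_0(K)$ such that if $\Fol(3n)\le K\,\Fol(n)<\infty$ for some $n\ge n_0(K)$, then $\G$ has polynomial growth. Indeed, for $v=\Fol(n)/2$ we have $\Lambda_1(v)>1/(dn)$ and $\Lambda_1(2Kv)\le1/(3dn)$, so Theorem~\ref{thm:main} applies.

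\item Hutchcroft \cite{hut} proves small-ball estimates for simple random walk, motivated by a conjecture of Lyons, Peres, Sun and Zheng \cite{lpsz} on occupation times, under the hypothesis that one of the two profiles is roughly slowly varying. By Corollary~\ref{cor:slow}, superpolynomial growth is enough to guarantee that hypothesis.
\end{itemize}

The proofs of Theorems~\ref{thm:lc} and~\ref{thm:effective} use part of the argument by which Tessera and Tointon \cite{ttDoub} show that small doubling of a large ball implies small tripling. They cover the ball by a few translates of an approximate group, arrange for these translates to behave like cosets, and use connectivity to move the coset representatives into a ball of bounded radius. The covering then propagates to all larger balls. This last part of their argument does not require the approximate group to be comparable in size to the ball. That matters here, since our hypothesis concerns F\o lner sets, which may be far larger than the balls under which they are almost invariant.

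Our main new step is to extract such a covering from a drop in the profile. For this we intersect a near-optimal set with its own translates, which on average at most doubles the energy; this averaging is due to Lieb \cite{lieb} in $\R^n$. If the profile drops by more than a factor $2$ then many of the intersections must be large, and the Balog--Szemer\'edi--Gowers theorem applies. Blachar \cite{blachar} has used an entropic form of that theorem, together with \cite{bgt}, to deduce polynomial growth from doubling of the entropy of a random walk.

Hutchcroft also suggests, after stating Conjecture~\ref{conj:hut}, that the word `roughly' should be unnecessary. We do not prove this in general, but a separate argument gives the following case, which includes all infinite finitely generated torsion groups and simple groups.
\begin{theorem}\label{thm:exact}
Suppose $\G$ is a Cayley graph of an infinite finitely generated group, no finite-index subgroup of which maps onto $\Z$. Then the spectral profile of $\G$ is slowly varying.
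\end{theorem}
What remains of Hutchcroft's stronger suggestion can be put as follows.
\begin{question}
Can the constant $2$ in Corollary~\ref{cor:slow} always be replaced by $1$?
\end{question}

\section{Covering balls by approximate groups}\label{sec:cover}
We treat graphs and groups together. In this section $G$ is a unimodular locally compact group with Haar measure $\mu$, generated by a precompact symmetric open set $S$ containing the identity. We fix $p\in\{1,2\}$, a compact subgroup $H$, and a Borel probability measure $\nu$. Let $\F$ be the set of continuous compactly supported functions $f:G\to[0,\infty)$ with $f(xh)=f(x)$ for all $h\in H$, and write $f^s(x)=f(xs)$. Define $\E_p$ by \eqref{eq:energy}, and set
\[
\Lambda_p(v)=\inf\{\E_p(f):f\in\F,\ \|f\|_p=1,\ \mu(\{f>0\})\le v\}.
\]
The function $\ell(g)=\|f^g-f\|_p$ satisfies $\ell(gg')\le\ell(g)+\ell(g')$. We assume that there is a constant $D$ such that
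\begin{equation}\label{eq:D}
\|f^s-f\|_p^p\le D\,\E_p(f)\qquad\text{for all }s\in S\text{ and }f\in\F.
\end{equation}

Two instances of this setting concern us. For the first, let $\G$ be a vertex-transitive graph of degree $d$ with a base vertex $o$, and suppose that the totally disconnected locally compact group $G=\Aut(\G)$ is unimodular. Let $H$ be the stabiliser of $o$, normalise so that $\mu(H)=1$, and let $S$ consist of the automorphisms moving $o$ a distance at most $1$. Then $\mu(S^n)=\beta_\G(n)$ \cite[Lemma 4.8]{ttTrof}, and $\F$ is the set of finitely supported non-negative functions on $\G$. Taking $\nu$ to be normalised Haar measure on $S\setminus H$ recovers the profiles of $\G$. Since $xs(o)$ is equal or adjacent to $x(o)$ for $s\in S$, \eqref{eq:D} holds with $D=2d$.

The second is the setting of Theorem~\ref{thm:lc}, with $H$ trivial. The function $1_S*1_S*1_S$ is continuous, and is positive on $S^3\supseteq\overline{S^2}$, so $\nu^{*3}\ge c\mu|_{S^2}$ for some $c>0$. For $s\in S$ we therefore have
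\[
\mu(S)\ell(s)\le\int_S\bigl(\ell(t)+\ell(t^{-1}s)\bigr)\,d\mu(t)\le2\int_{S^2}\ell\,d\mu\le\frac6c\int_G\ell\,d\nu\le\frac6c\bigl(2\E_p(f)\bigr)^{1/p},
\]
which gives \eqref{eq:D}.

By a \emph{$k$-approximate group} we mean a symmetric set $U$ containing the identity such that $k$ left translates of $U$ suffice to cover $U^2$. The goal of this section is the following result.
\begin{prop}\label{prop:cover}
For every $K\ge1$ and $\eps\in(0,1]$ there is an integer $k\ll_\eps K^{O(1)}$ with the following property. Suppose $v,\lambda>0$ satisfy
\begin{equation}\label{eq:drop}
\Lambda_p(Kv)<\lambda\qquad\text{and}\qquad\Lambda_p(v)\ge(2+\eps)\lambda,
\end{equation}
and that $n\in\N$ satisfies $n\le k^{-1}(D\lambda)^{-1/p}$. Then there exist a precompact open $k$-approximate group $U$ with $\mu(U)\le kv$, and a set $X$ of size at most $k$, such that $S^n\subseteq XU$.
\end{prop}
The approximate group comes from Tao's non-commutative Balog--Szemer\'edi--Gowers theorem. The next statement is that theorem for the pair of sets $B,B^{-1}$; squaring the approximate group ensures that it contains the identity.
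\begin{theorem}[Tao {\cite[Theorem 5.4]{tao}}]\label{thm:bsg}
Let $L\ge2$, and suppose $B$ is a non-empty precompact open subset of a unimodular locally compact group $G$ with $\int_G\mu(B\cap gB)^2\,d\mu(g)\ge\mu(B)^3/L$. Then there exist a precompact open $L^{O(1)}$-approximate group $W$ and $z\in G$ such that $\mu(W)\le L^{O(1)}\mu(B)$ and $\mu(B\cap zW)\ge L^{-O(1)}\mu(B)$.
\end{theorem}
We need two lemmas in order to verify its hypothesis. The first provides a near-optimal function without tall peaks.
\begin{lemma}\label{lem:flat}
If \eqref{eq:drop} holds then there exists $f\in\F$ with $\|f\|_p=1$ and $\mu(\{f>0\})\le Kv$ such that $\|f\|_\infty^p\ll_\eps1/v$ and $\E_p(f)\le(1+\eps/4)\lambda$.
\end{lemma}
\begin{proof}
Take $f_0\in\F$ with $\|f_0\|_p=1$, $\mu(\{f_0>0\})\le Kv$ and $\E_p(f_0)\le\lambda$, and put $\eta=\eps/20$. Since
\[
\int_0^\infty t^p\mu(\{f_0>t\})\,\frac{dt}t=\frac1p\le1,
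\]
there is $t$ between $v^{-1/p}$ and $e^{1/\eta^2}v^{-1/p}$ with $t^p\mu(\{f_0>t\})\le\eta^2$. In particular $\mu(\{f_0>t\})\le v$. Set $f_1=\min\{f_0,t\}$, $f_2=f_0-f_1$ and $a_i=\|f_i\|_p^p$.

The differences $f_1(x)-f_1(y)$ and $f_2(x)-f_2(y)$ never have opposite signs, so $\E_p(f_1)+\E_p(f_2)\le\lambda$. Moreover, $\E_p(f_2)\ge2\lambda a_2$ by \eqref{eq:drop}. Thus $a_2\le1/2$ and $\E_p(f_1)\le(1-a_2)\lambda$. If $p=1$ then $a_1=1-a_2$, whilst if $p=2$ then Cauchy--Schwarz gives
\[
1-a_1-a_2=2t\|f_2\|_1\le2t\,\mu(\{f_0>t\})^{1/2}\|f_2\|_2\le2\eta.
\]
In both cases $a_1\ge(1-4\eta)(1-a_2)\ge2/5$. As $(1-4\eta)^{-1}\le1+\eps/4$, we may take $f=f_1/\|f_1\|_p$.
\end{proof}
The second is Lieb's averaging argument \cite{lieb}, and is the source of the constant $2$.
\begin{lemma}\label{lem:lieb}
Suppose $f\in\F$ has $\|f\|_p=1$, and for $g\in G$ define $f_g\in\F$ by $f_g(x)=f(x)f(gx)$. Then
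\[
\int_G\|f_g\|_p^p\,d\mu(g)=1\qquad\text{and}\qquad\int_G\E_p(f_g)\,d\mu(g)\le2\E_p(f).
\]
\end{lemma}
\begin{proof}
By unimodularity, the map $(x,g)\mapsto(x,gx)$ preserves $\mu\times\mu$. This gives the first assertion, and shows that for each $s\in G$ we have
\[
\int_G\|(f_g)^s-f_g\|_p^p\,d\mu(g)=\int_G\int_G|f^s(x)f^s(y)-f(x)f(y)|^p\,d\mu(x)\,d\mu(y).
\]
If $p=1$ then the right-hand side is at most $2\|f^s-f\|_1$ by the triangle inequality. If $p=2$ then it is equal to $2-2\langle f^s,f\rangle^2\le4-4\langle f^s,f\rangle=2\|f^s-f\|_2^2$. Integrating with respect to $\nu$ completes the proof.
\end{proof}
\begin{proof}[Proof of Proposition~\ref{prop:cover}]
In this proof $a\lesssim b$ means $a\ll_\eps K^{O(1)}b$. Let $f$ be given by Lemma~\ref{lem:flat}, and set
\[
A=\{f>0\},\qquad T=\{g\in G:\mu(A\cap g^{-1}A)>v\}.
\]
Since $\int_G\mu(A\cap g^{-1}A)\,d\mu(g)=\mu(A)^2$, we have $\mu(T)\le K^2v$. If $g\notin T$ then $\mu(\{f_g>0\})\le v$, and so $\E_p(f_g)\ge(2+\eps)\lambda\|f_g\|_p^p$ by \eqref{eq:drop}. Lemma~\ref{lem:lieb} therefore shows that
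\[
\int_{G\setminus T}\|f_g\|_p^p\,d\mu(g)\le\frac{2(1+\eps/4)}{2+\eps}\le1-\frac\eps6,
\]
and hence that
\begin{equation}\label{eq:T}
\int_G\int_G1_T(yx^{-1})f(x)^pf(y)^p\,d\mu(x)\,d\mu(y)=\int_T\|f_g\|_p^p\,d\mu(g)\ge\frac\eps6.
\end{equation}

Let $B$ be the precompact open set on which $f^p>\eps/(24Kv)$. The integral of $f^p$ outside $B$ is at most $\eps/24$, so the pairs $(x,y)\in B\times B$ contribute at least $\eps/12$ to \eqref{eq:T}. As $f^p\ll_\eps1/v$, this means that
\[
\int_T\mu(B\cap g^{-1}B)\,d\mu(g)\gg_\eps v^2.
\]
The left-hand side is at most $\mu(B)^2$, so $v\ll_\eps\mu(B)\le Kv$. Cauchy--Schwarz and the bound on $\mu(T)$ give
\[
\int_G\mu(B\cap gB)^2\,d\mu(g)\gg_\eps\frac{v^3}{K^2}\gtrsim\mu(B)^3.
\]
Theorem~\ref{thm:bsg} now provides $z\in G$ and a precompact open $k_1$-approximate group $W$, with $k_1\lesssim1$ and $\mu(W)\lesssim v$, such that $B'=B\cap zW$ has measure $\mu(B')\gtrsim v$.

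Let $g\in S^n$. By \eqref{eq:D} and subadditivity we have $\|f^g-f\|_p^p\le2n^pD\lambda\le2/k$. If $x\in B'$ and $xg\notin A$ then $|f(xg)-f(x)|^p>\eps/(24Kv)$, so the set of such $x$ has measure at most $48Kv/(\eps k)$. For a suitable $k\lesssim1$ this is at most $\mu(B')/2$, and we conclude that
\[
\mu(zWg\cap A)\ge\mu(B'g\cap A)\ge\mu(B')/2\qquad\text{for every }g\in S^n.
\]
Consequently, any set $Y\subseteq S^n$ for which the sets $Wy$ with $y\in Y$ are disjoint has size at most $2\mu(A)/\mu(B')\lesssim1$. A maximal such $Y$ satisfies $S^n\subseteq W^2Y$, and taking inverses gives $S^n\subseteq Y^{-1}W^2$. The set $U=W^2$ is a precompact open $k_1^3$-approximate group of measure at most $k_1\mu(W)$. After increasing $k$ if necessary, the proposition therefore holds with $X=Y^{-1}$.
\end{proof}

\section{From one ball to all larger balls}
Proposition~\ref{prop:cover} concerns a single ball, and cannot simply be iterated, because $(XU)^m$ need not be covered by few translates of a power of $U$. The remedy is the local coset argument of Tessera and Tointon. The following statement combines the three steps of \cite[\S3]{ttDoub}, and we include a proof for completeness. When $U$ is a subgroup it reduces to an observation used in \cite[Corollary 11.2]{bgt}.
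\begin{prop}[Tessera--Tointon]\label{prop:cosets}
Let $k,n\in\N$ with $n\ge2k$. Suppose $S$ and $U$ are symmetric subsets of a group, both containing the identity, and that $S^n\subseteq XU$ for some set $X$ of size at most $k$. Then there exists $Y\subseteq S^{k-1}$ of size at most $k$ such that
\[
S^{mn}\subseteq YU^{4\cdot5^{k-1}m}\qquad\text{for all }m\in\N.
\]
\end{prop}
\begin{proof}
Start with $V=U$. For as long as there are distinct $x,y\in X$ with $x\in yV^4$, delete $x$ from $X$ and replace $V$ by $V^5$. This preserves the inclusion $S^n\subseteq XV$ and stops after at most $k-1$ steps. We then have $V\subseteq U^{5^{k-1}}$ and
\begin{equation}\label{eq:sep}
x\notin yV^4\qquad\text{for all distinct }x,y\in X.
\end{equation}

For $0\le r\le n$ let $X_r$ be the set of those $x\in X$ for which $xV$ meets $S^r$, so that $S^r\subseteq X_rV$. These sets are non-empty and increasing, so $X_{r+1}=X_r$ for some $r\le k-1$. Form $Y$ by choosing one element of $xV\cap S^r$ for each $x\in X_r$, and note that $X_rV\subseteq YV^2$.

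We show by induction that $S^t\subseteq X_rV$ for all $t\le n$, the case $t=0$ being clear. If this holds for some $t<n$ then
\[
S^{t+1}\subseteq SYV^2\subseteq S^{r+1}V^2\subseteq X_rV^3.
\]
Each element of $S^{t+1}$ also lies in $xV$ for some $x\in X$. This $x$ belongs to $X_rV^4$, and hence to $X_r$ by \eqref{eq:sep}, which completes the induction.

In particular $S^n\subseteq YV^2$. Writing $h=n-k+1$, we have $S^h\subseteq YV^2$ and $S^hY\subseteq S^n\subseteq YV^2$, and hence $S^{jh}\subseteq YV^{2j}$ for all $j\in\N$. Since $2h\ge n$, it remains to take $j=2m$.
\end{proof}
If $U$ is a $k$-approximate group then $U^j$ is covered by $k^{j-1}$ left translates of $U$, so we obtain the following volume bound.
\begin{corollary}\label{cor:volume}
Suppose in addition that $S$ and $U$ are precompact open subsets of a locally compact group with left Haar measure $\mu$, and that $U$ is a $k$-approximate group. Then $\mu(S^{mn})\le k^{4\cdot5^{k-1}m}\mu(U)$ for all $m\in\N$.
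\end{corollary}
To apply these results to graphs we must dispose of the non-unimodular case. The next lemma is a quantitative form of a result of Soardi and Woess \cite{sw}.
\begin{lemma}\label{lem:unimod}
If $\G$ is a vertex-transitive graph of degree $d$ and $G=\Aut(\G)$ is not unimodular, then $\Lambda_1\ge1/d$ and $\Lambda_2\ge1/(2d^2)$.
\end{lemma}
\begin{proof}
Non-unimodularity means that there are adjacent vertices $x,y$ for which the stabiliser orbits have different sizes $a=|G_xy|$ and $b=|G_yx|$ (see \cite{sw}). Among the oriented edges in the $G$-orbit of $(x,y)$, each vertex is the tail of $a$ and the head of $b$. For finite $A\subseteq\G$, the numbers of these edges leaving and entering $A$ thus differ by $|a-b||A|$, and so $|\partial A|\ge|A|$. This proves the first bound, and the second follows from Cheeger's inequality $\Lambda_2\ge\Lambda_1^2/2$.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{thm:effective}]
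Let $k$ be twice the integer given by Proposition~\ref{prop:cover}. Since $\Lambda_1(Kv)<1/d$, Lemma~\ref{lem:unimod} shows that $\Aut(\G)$ is unimodular. Choose $\lambda$ slightly larger than $\Lambda_1(Kv)$, so that \eqref{eq:drop} holds and $kdn\lambda\le1$. Proposition~\ref{prop:cover}, with $D=2d$, covers $S^n$ by at most $k$ translates of a precompact open $k$-approximate group of measure at most $kv$. Corollary~\ref{cor:volume} then gives $\beta_\G(mn)\le k^{4\cdot5^{k-1}m+1}v\le k^{5^km}v$.
\end{proof}

\section{A drop in the profile implies polynomial growth}
Corollary~\ref{cor:volume} rules out exponential growth. To rule out intermediate growth as well, we use two structure theorems.
\begin{theorem}[Breuillard--Green--Tao {\cite[Theorem 1.6]{bgt}}]\label{thm:bgt}
A finite $k$-approximate group is covered by $O_k(1)$ left cosets of a subgroup that has a finite normal subgroup with finitely generated nilpotent quotient.
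\end{theorem}
\begin{theorem}[Carolino {\cite[Theorem 1.9]{car}}; see {\cite[Theorem 6.10]{ttTrof}}]\label{thm:car}
A precompact open $k$-approximate group in a locally compact group is covered by $O_k(1)$ left cosets of a subgroup $L$ that has a compact normal subgroup $N$ for which $L/N$ is a Lie group.
\end{theorem}
Call a locally compact group \emph{compact-by-nilpotent} if it has a compact open normal subgroup with finitely generated nilpotent quotient. Such a group has polynomial growth, as does any group containing it as an open subgroup of finite index.
\begin{prop}\label{prop:td}
For each $k\in\N$ there exists $n_1=n_1(k)$ such that the following holds. Let $G$ be a totally disconnected locally compact group generated by a precompact symmetric open set $S$ containing the identity. If $S^{n_1}$ is covered by $k$ left translates of a precompact open $k$-approximate group $U$, then $G$ has a compact-by-nilpotent open subgroup of finite index.
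\end{prop}
\begin{proof}
Let $L$ and $N$ be given by Theorem~\ref{thm:car}. The group $L$ is locally compact, hence closed, and finitely many of its cosets cover $U$, so it is open. The quotient $L/N$ is a totally disconnected Lie group, hence discrete.

If a left translate of $U$ meets a left coset of $L$, then the intersection lies in a left translate of $U^2\cap L$. It follows that $U$ is covered by $O_k(1)$ left translates of $U^2\cap L$. Since $U^4$ is covered by $k^3$ translates of $U$, it also follows that $U^2\cap L$ is a $k^3$-approximate group. Its image in $L/N$ is finite, so we may apply Theorem~\ref{thm:bgt} and pull back to $L$. This gives a compact-by-nilpotent open subgroup $L_1$ such that $S^{n_1}$ is covered by at most $k'$ left cosets of $L_1$, where $k'$ depends only on $k$.

Take $n_1=2k'$. Proposition~\ref{prop:cosets}, applied with $L_1$ in place of $U$, gives a finite set $Y$ with $S^{mn_1}\subseteq YL_1$ for all $m$, and so $G=YL_1$.
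\end{proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take $\delta<1/4$, so that $G=\Aut(\G)$ is unimodular by Lemma~\ref{lem:unimod}. Choose $\lambda\le2\delta/d^p$ satisfying \eqref{eq:drop}. As $D=2d$, we have $D\lambda\le4\delta$. Let $k=k(K,\eps)$ be given by Proposition~\ref{prop:cover}, and take $\delta$ so small that $n_1(k)\le k^{-1}(4\delta)^{-1/2}$. Propositions~\ref{prop:cover} and~\ref{prop:td} then show that $G$ has polynomial growth, and hence so does $\G$.
\end{proof}
\begin{proof}[Proof of Corollary~\ref{cor:slow}]
The function $\Lambda_p$ is positive and non-increasing. If its limit is positive then $\Lambda_p(v)/\Lambda_p(Kv)\to1$, and otherwise the first assertion is immediate from Theorem~\ref{thm:main}.

Set $h(x)=-\log\Lambda_p(e^x)$. For each fixed $t>0$ we have $0\le h(x+t)-h(x)\le\log3$ for all large $x$. We can therefore choose $x_0<x_1<\cdots$ such that $x_{i+1}-x_i\to\infty$ and $h(x_{i+1})-h(x_i)\le\log3$ for all $i$. Let $h_0$ agree with $h$ at these points and be affine between them. Then $|h-h_0|\le\log3$ on $[x_0,\infty)$, and the slope of $h_0$ tends to zero, so $v\mapsto\exp(-h_0(\log v))$ is the required slowly varying function.
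\end{proof}

For a connected Lie group, Theorem~\ref{thm:car} is satisfied by the whole group and gives no information about growth. In Theorem~\ref{thm:lc} the identity component $G^0$ is instead controlled by Corollary~\ref{cor:volume}, through the following lemma. It belongs to the circle of results in \cite{gui,jen,los}, and we give a proof for want of a reference in exactly this form.
\begin{lemma}\label{lem:lie}
Suppose $G$ is a compactly generated locally compact group of subexponential growth, and that $G/G^0$ has a compact-by-nilpotent open subgroup of finite index. Then $G$ has polynomial growth.
\end{lemma}
\begin{proof}
Passing to an open subgroup of finite index, or factoring out a compact normal subgroup, does not affect the type of growth. We may thus assume that $G$ has an open normal subgroup $G_1$ with $G_1/G^0$ compact and $G/G_1$ nilpotent. By the Gleason--Yamabe theorem \cite{mz}, $G_1$ has a largest compact normal subgroup, and the quotient by it is a Lie group with finitely many components. This subgroup is normal in $G$, and we factor it out. Now $G$ is a Lie group, $G/G^0$ is finitely generated and virtually nilpotent, and $G^0$ has no non-trivial compact normal subgroup. In particular, the nilradical $M$ of $G^0$ is simply connected. A connected Lie group of subexponential growth has polynomial growth and is compact modulo its radical \cite{gui,jen}, and this applies to $G^0$. Fix a precompact symmetric open generating set $S$ of $G$ containing the identity.

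We claim that every eigenvalue of every $\Ad(g)$ with $g\in G$ has modulus $1$. Let $\mathfrak g\supseteq\mathfrak r\supseteq\mathfrak m$ be the Lie algebra of $G$, its radical and its nilradical. The group $\Aut(\mathfrak g)$ preserves the definite Killing form of $\mathfrak g/\mathfrak r$. It acts on $\mathfrak r/\mathfrak m$ through a finite group, since it has finitely many components and derivations of $\mathfrak g$ map $\mathfrak r$ into $\mathfrak m$. An eigenvalue of modulus other than $1$ would therefore occur on a quotient $M_i/M_{i+1}$ of the lower central series of $M$. After replacing $g$ by a positive or negative power, we would obtain a non-zero continuous homomorphism $\chi:M_i\to\mathbb C$ with $\chi(gug^{-1})=\theta\chi(u)$ and $|\theta|\ge2$. Choose $u\in M_i$ with $|\chi(u)|>\sup_{S^2\cap M_i}|\chi|$. The $2^m$ products
\[
w=\prod_{j=0}^{m-1}g^ju^{e_j}g^{-j}\qquad(e_j\in\{0,1\})
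\]
lie in $M_i\cap S^{O(m)}$, and their images under $\chi$ differ pairwise by at least $|\chi(u)|$. The sets $wS$ are then disjoint, which contradicts subexponential growth and proves the claim.

By the claim, $\Ad(G)$ has bounded traces on each composition factor of $\mathfrak g\otimes\mathbb C$, and so is bounded there by Burnside's theorem. Thus $\Ad(G)$ is block triangular with bounded diagonal blocks, and $\|\Ad(g)\|\ll r^{O(1)}$ for $g\in S^r$. Here and below the implied constants depend on $G$ and $S$.

Choose a finite symmetric set $F\subseteq G$ and a compact set $V\subseteq G^0$ with $S\subseteq FV$. Each $g\in S^r\cap G^0$ is a product of $r$ conjugates of elements of $V$, by words of length at most $r$ in $F$, followed by a word of length $r$ in $F$ that is trivial in $G/G^0$. The group $G/G^0$ is finitely presented with polynomial Dehn function \cite{ghr}, so this last word is a product of $r^{O(1)}$ conjugates of finitely many fixed elements of $G^0$, by words of length $r^{O(1)}$. In a left-invariant Riemannian metric on $G^0$, conjugation by $h$ has Lipschitz constant at most $\|\Ad(h)\|$. It follows that $S^r\cap G^0$ lies in a ball of radius $O(r^{O(1)})$ in $G^0$, and so has polynomially bounded measure. Finally, $S^r$ meets polynomially many cosets of $G^0$, and meets each of them inside a left translate of $S^{2r}\cap G^0$.
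\end{proof}
\begin{proof}[Proof of Theorem~\ref{thm:lc}]
Suppose that $\Lambda_p(v)>(2+\eps)\Lambda_p(Kv)$ for arbitrarily large $v$. Then $\Lambda_p(v)\to0$, so \eqref{eq:drop} holds with arbitrarily small $\lambda$. By Proposition~\ref{prop:cover}, there is a fixed $k$ such that every ball $S^n$ is covered by $k$ left translates of some precompact open $k$-approximate group. Corollary~\ref{cor:volume} gives
\[
\limsup_{r\to\infty}\frac{\log\mu(S^r)}r\le\frac{4\cdot5^{k-1}\log k}n
\]
for every $n\ge2k$, so $G$ has subexponential growth. The coverings descend to $G/G^0$, to which Proposition~\ref{prop:td} therefore applies. Lemma~\ref{lem:lie} now shows that $G$ has polynomial growth, contrary to hypothesis.
\end{proof}

\section{Exact slow variation}
The factor $2$ in Lemma~\ref{lem:lieb} arises because we cut $f$ using a translate of itself. To prove Theorem~\ref{thm:exact} we cut it using a harmonic cocycle, which costs far less energy. The cocycles in question were used by Peres and Zheng to prove small-ball estimates, in unpublished work described in \cite{hut}.
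\begin{theorem}[Shalom; Erschler--Ozawa]\label{thm:eo}
Let $(X_t)$ be simple random walk from the identity on a Cayley graph of an infinite finitely generated amenable group $G$, no finite-index subgroup of which maps onto $\Z$. Then there is a map $b$ from $G$ to a real Hilbert space such that $\|b(x)-b(y)\|=\|b(x^{-1}y)\|$ for all $x,y\in G$, and $\|b(X_t)\|^2/t\to1$ in probability.
\end{theorem}
Indeed, by \cite[Theorem 4.3.1]{sha} such a group does not have property $H_{\mathrm{FD}}$, so it has a non-zero harmonic cocycle with values in a weakly mixing representation. The convergence for such cocycles, suitably normalised, is proved in \cite[\S2]{eo}.
\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We may assume that the group is amenable, since otherwise $\Lambda_2$ has a positive limit. If the theorem fails then there are $K\ge1$ and $\eps\in(0,1]$ such that $\Lambda_2(Kv)<\lambda$ and $\Lambda_2(v)\ge(1+\eps)\lambda$ for pairs $(v,\lambda)$ with $\lambda$ arbitrarily small. Take $f\ge0$ with $\|f\|_2=1$ and $\E_2(f)\le\lambda$, supported on a set $A$ of size at most $Kv$. Implied constants may depend on $\G$, $K$, $\eps$ and the map $b$ of Theorem~\ref{thm:eo}.

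Let $Z$ be a centred Gaussian process on $\G$ with covariance $\langle b(x),b(y)\rangle$, and fix a smooth function $\chi\ge0$ supported in $[0,1]$ with $\int\chi^2=1$. For $R>0$ and $u\in\R$ set $w(x)=\chi(Z(x)/R+u)$. With respect to the law of $Z$ and Lebesgue measure in $u$, each $w(x)$ is a unit vector in $L^2$, and $\|w(x)-w(y)\|\ll1/R$ for $x\sim y$. The identity
\[
\|f(x)w(x)-f(y)w(y)\|^2=(f(x)-f(y))^2+f(x)f(y)\|w(x)-w(y)\|^2
\]
shows that the integral of $\E_2(fw)$ is at most $\lambda+O(R^{-2})$, whilst that of $\|fw\|_2^2$ is $1$. Choose $R\asymp\lambda^{-1/2}$ so that the former is at most $(1+\eps/2)\lambda$. Then the pairs $(Z,u)$ for which $fw$ has support of size more than $v$ contribute at least $\eps/4$ to the latter. The values of $Z$ on the support of $w$ lie within $R$ of one another, so
\[
\sum_{x,y\in A}f(x)^2\,\Prob\bigl(|Z(x)-Z(y)|\le R\bigr)\ge\frac{\eps v}4.
\]
The probability here is at most $R/\|b(x)-b(y)\|$, so the pairs with $\|b(x)-b(y)\|>R'=8KR/\eps$ contribute at most $\eps v/8$. Hence there is $y\in A$ such that the sum of $f(x)^2$ over those $x$ with $\|b(x)-b(y)\|\le R'$ is at least $\eps/(8K)$.

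Multiply $f$ by the cut-off $x\mapsto\min\{1,(2-\|b(x)-b(y)\|/R')_+\}$ and normalise. This gives a unit vector $h$ with $\E_2(h)\ll\lambda$, whose support is mapped by $b$ into a ball of radius $2R'$. Let $P$ be the transition operator of the walk, and let $t$ be the least even integer exceeding $32R'^2$, so that $t\asymp1/\lambda$. By the spectral theorem and Jensen's inequality,
\[
\Prob\bigl(\|b(X_t)\|\le4R'\bigr)\ge\langle P^th,h\rangle\ge(1-\E_2(h))^t\gg1
\]
for small $\lambda$. Since $(4R')^2<t/2$, this contradicts Theorem~\ref{thm:eo} as $\lambda\to0$.
\end{proof}

\end{document}
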